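\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Dense dilations for $\times p,\times q,\times r$]{Dense dilations and topological rigidity for $\times p,\times q,\times r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
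We prove that for pairwise coprime $p,q,r\ge 2$ and every $\eps>0$, every sufficiently large subset of the circle, and so every infinite one, has an $\eps$-dense dilation by an integer of the form $p^{n_1}q^{n_2}r^{n_3}$. It follows that every nonfinitary invariant random compact for this action has the circle in its support. It also follows that a $\Z^3$-action on an infinite connected compact metric space can have the Glasner property, which answers a question of Fish and Sanadhya. The main step is a version of Furstenberg's density theorem for three multiplicatively independent multipliers on tori of every dimension. It implies, with no assumption on entropy, that the support of every ergodic invariant measure on $\T^k$ is a finite union of rational translates of a subtorus.
\end{abstract}
\maketitle

\section{Introduction}
Write $\T=\R/\Z$, and let the natural numbers act on $\T$ and on $\T^k$ by multiplication. Integers greater than one are multiplicatively independent if their logarithms are linearly independent over $\Q$. By Furstenberg's theorem~\cite{Furstenberg}, two such multipliers have no common closed invariant set in $\T$ apart from finite sets and $\T$ itself.

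Glasner~\cite{Glasner} found a related phenomenon which requires no invariance: every infinite $Y\subset\T$ has, for each $\eps>0$, an integer dilation $gY$ which is $\eps$-dense, meaning that it meets every open ball of radius $\eps$. A set of integers from which $g$ can always be chosen is called a \emph{Glasner set}, and more generally an action has the \emph{Glasner property} if every infinite set has $\eps$-dense images for all $\eps>0$. The squares and the primes are Glasner sets~\cite{BerendPeres,AlonPeres}.

Kra and Schmieding~\cite{KSirc} introduced a measurable counterpart. Let $\CK(\T)$ be the space of nonempty compact subsets of $\T$ with the Hausdorff metric. An \emph{invariant random compact} (IRC) for a semigroup of multipliers is an invariant Borel probability measure on $\CK(\T)$, and it is \emph{nonfinitary} if almost every set is infinite. For the whole semigroup $\N$ the only nonfinitary IRC is $\delta_{\T}$~\cite{KSicrigid}, and it is asked in~\cite{KSirc} whether two multiplicatively independent multipliers are enough for this. Schmieding~\cite{Schmieding} proved that they are if almost every set has positive Hausdorff dimension, and deduced that Ahlfors-regular sets of positive dimension have dense dilations. For arbitrary infinite sets, the following is raised in~\cite{Schmieding} for $2$ and $3$, and in general in~\cite[Question 1.6]{FishSanadhya}.\\

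\textbf{Question: } Is the semigroup generated by coprime $p,q\ge2$ a Glasner set?\\

As far as we know, no finitely generated multiplicative semigroup of integers has been shown to be a Glasner set. We prove that three generators suffice, with no hypothesis on $Y$ other than its cardinality. Given $p,q,r$, we write
$$g_n=p^{n_1}q^{n_2}r^{n_3}\quad(n\in\Z^3),\qquad \Sigma=\{g_n:n_1,n_2,n_3\ge0\}.$$

\begin{theorem}\label{thm:glasner}
Suppose $p,q,r\ge2$ are pairwise coprime. For every $\eps>0$ there exists $N$ such that if $Y\subset\T$ has at least $N$ points, then $gY$ is $\eps$-dense in $\T$ for some $g\in\Sigma$. In particular, $\Sigma$ is a Glasner set.
\end{theorem}

Multiplicative independence alone is not enough, for the same reason that $2$ and $6$ do not generate a Glasner set (see~\cite{BerendPeres,Schmieding}). Indeed, if $g$ is a product of $t$ factors from $\{2,6,10\}$, then $g2^{-10^j}$ is an integer when $10^j\le t$ and is less than $1/100$ when $10^j\ge10t$. So every such dilation of $\{2^{-10^j}:j\ge1\}$ has at most one point at distance more than $1/100$ from $0$.

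\begin{corollary}\label{cor:irc}
Suppose $p,q,r\ge2$ are pairwise coprime.
\begin{enumerate}
\item A closed $\Sigma$-invariant subset of $\CK(\T)$ either has $\T$ as an element or consists of finite sets of bounded cardinality.
\item Every nonfinitary IRC for $\Sigma$ has $\T$ in its support.
\item The $\Z^3$-action generated by $p,q,r$ on the solenoid dual to $\Z[1/pqr]$ has the Glasner property.
\end{enumerate}
\end{corollary}

Part (3) answers a question of Fish and Sanadhya~\cite[Question 1.7(a)]{FishSanadhya}, who asked whether some $\Z^d$-action on an infinite connected compact metric space has the Glasner property.

To make $gY$ dense one must control many points at once, so Theorem~\ref{thm:glasner} concerns orbits in $\T^k$ with $k$ arbitrarily large and the multipliers fixed. Meiri and Peres~\cite{MeiriPeres} proved that closed subsets of $\T^k$ invariant under two coprime multipliers have integer Hausdorff dimension. Lindenstrauss and Wang~\cite{LindenstraussWang} classified the orbit closures of pairs of points for Cartan actions of rank at least three, and H.~Yu~\cite{HanYu} treated $\times2,\times3,\times5$ on $\T^2$. In higher dimensions the direct analogue of Furstenberg's theorem is false: Maucourant~\cite{Maucourant} used Liouville numbers to construct points which lie in no proper closed subgroup and whose orbits are not dense. Our second theorem says that, in every dimension, exponentially close approach to one of finitely many subgroups is the only obstruction to $\delta$-density. Here $\|\cdot\|$ is the distance to $0$ in $\T$.

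\begin{theorem}\label{thm:torus}
Suppose $p,q,r\ge2$ are multiplicatively independent. For every $k\ge1$ and $\delta>0$ there exist $M,N_0$ and $\eps>0$ such that the following holds. If $y\in\T^k$, $N\ge N_0$, and
\begin{equation}\label{eqn:hypothesis}
\|g_n\,\chi\cdot y\|\ge e^{-\eps N}
\end{equation}
for all $n\in\{0,\ldots,N\}^3$ and all $\chi\in\Z^k$ with $0<|\chi|\le M$, then $\{g_ny:n\in\{0,\ldots,N\}^3\}$ is $\delta$-dense in $\T^k$.
\end{theorem}

\begin{corollary}\label{cor:torus}
Suppose $p,q,r\ge2$ are multiplicatively independent and $k\ge1$.
\begin{enumerate}
\item If $1,\alpha_1,\ldots,\alpha_k$ are real algebraic numbers which are linearly independent over $\Q$, then $\Sigma\cdot(\alpha_1,\ldots,\alpha_k)$ is dense in $\T^k$.
\item For every $\delta>0$ there is a finite union $\CH$ of proper closed subgroups of $\T^k$ such that every $\Sigma$-invariant Borel probability measure whose support is not $\delta$-dense gives full measure to $\CH$.
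\item The support of every ergodic $\Sigma$-invariant Borel probability measure on $\T^k$ is a finite union of rational translates of a subtorus.
\end{enumerate}
\end{corollary}

We do not settle the Question for two multipliers, and we do not prove that $\delta_\T$ is the only nonfinitary IRC for three.

We now describe the proofs. We work on a solenoid, where $\Sigma$ extends to an action of $\Z^3$. The times $n$ at which $g_nx$ is close to $0$ fill out a family of disjoint convex polyhedra. Using the Subspace Theorem we show that, for $L$ large, a ball of radius $KL$ sees only $O(K\log K)$ polyhedra of size at least $L$. It takes about $K^2$ sets of size $L$ to cover a plane section of the ball. A Cantor set construction therefore finds many times, close to any prescribed plane, at which an orbit keeps away from finitely many given subgroups. This is where the third multiplier is needed: with two, the plane becomes a line, which the polyhedra can cover.

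We use this construction twice. Following two nearby points to the plane along which they separate, we show that the part of an invariant set lying away from the given subgroups has positive dimension. Then a mean square estimate along a second plane converts positive dimension into a problem on a torus of smaller dimension, and Theorem~\ref{thm:torus} follows by induction. Theorem~\ref{thm:glasner} is deduced by using Ramsey's theorem to select suitable points of $Y$.

Obtaining positive dimension from differences and Baker's theorem, and then density from positive dimension, is the scheme used on the circle by Bourgain, Lindenstrauss, Michel and Venkatesh~\cite{BLMV}. The mean square estimate goes back to Host~\cite{Host}, and the passage to a quotient torus is in the spirit of~\cite{MeiriPeres}. The extra room along Lyapunov hyperplanes in rank three is also exploited in~\cite{LindenstraussWang}. Our counting lemma is related to the bound of Bugeaud, Corvaja and Zannier~\cite{BCZ} for $\gcd(2^n-1,3^n-1)$, and its proof compares weighted filtrations in the manner of Faltings and W\"ustholz~\cite{FaltingsWustholz}.

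Theorem~\ref{thm:torus} is proved in Section~\ref{sec:torus}, Theorem~\ref{thm:glasner} in Section~\ref{sec:glasner}, and the corollaries in Section~\ref{sec:corollaries}.

\section{Notation and background}
Throughout, $p,q,r\ge2$ are multiplicatively independent and $b=pqr$. The letters $C,C_0,C_1,\ldots$ denote constants at least one which depend only on $p,q,r$, and the value of $C$ may change from line to line. Logarithms are natural, and $e(x)=e^{2\pi ix}$. On $\R^3$ we use the Euclidean norm, with closed balls $B(t,R)$. All other products carry the maximum norm or metric.

\subsection{The solenoid}
Let $S$ consist of $\infty$ and the primes dividing $b$, and let $s=|S|$. Set
$$A=\Z[1/b],\qquad \BA=\prod_{v\in S}\Q_v,\qquad |\xi|=\max_{v\in S}|\xi_v|_v,$$
where $\Q_\infty=\R$. We embed $A$ diagonally in $\BA$. The product formula gives
\begin{equation}\label{eqn:product}
\prod_{v\in S}|a|_v\ge1\quad\textrm{for }0\ne a\in A,
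\end{equation}
and in particular $|a|\ge1$. The quotient $X=\BA/A$ is the compact connected group dual to $A$, and $\Z^3$ acts on it through multiplication by the $g_n$. A point $x\in X$ is a coset of $A$, whose elements we call the \emph{lifts} of $x$. We let $\|x\|$ be the least norm of a lift of $x$, and give $X$ the metric $\|x-x'\|$.

Every $x$ has a lift $\xi$ with $\xi_v\in\Z_v$ for all finite $v$, and this lift is unique modulo $\Z$. Setting $\pi(x)=\xi_\infty\bmod1$ defines a continuous surjective homomorphism $\pi\colon X\to\T$, which we also apply coordinatewise on $X^k$. Directly from the definitions, $\|\pi(x)\|\le\|x\|\le1$ and
\begin{equation}\label{eqn:recover}
\|b^jx\|\le\max\{b^j\|\pi(x)\|,2^{-j}\}\quad\textrm{for }j\ge0.
\end{equation}

\subsection{Depth}
For $v\in S$ let $\lambda_v\colon\R^3\to\R$ be the linear functional with $\lambda_v(n)=\log|g_n|_v$. These functionals are nonzero and their sum is zero. Let $\Lambda\ge1$ be a bound for their norms. For $\xi\in\BA$ and $\Xi\subset\BA$ we define functions on $\R^3$ by
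$$\tau_\xi(t)=\min_{v\in S}\bigl(-\log|\xi_v|_v-\lambda_v(t)\bigr),\qquad D_\Xi(t)=\sup_{\xi\in\Xi}\tau_\xi(t).$$
If $\xi\neq0$ then $\tau_\xi$ is concave and $\Lambda$-Lipschitz, while $\tau_0=\infty$. Taking $\Xi$ to be a coset $x\in X$ gives the \emph{depth} $D_x$ of $x$, and in this case the supremum is attained. For $n\in\Z^3$ we have
$$D_x(n)=-\log\|g_nx\|\ge0,\qquad D_{g_nx}(t)=D_x(t+n).$$
If $x\ne0$ then $D_x$ is $\Lambda$-Lipschitz, and hence $D_x\ge-\Lambda$. Moreover,
\begin{equation}\label{eqn:disjoint}
\{\tau_\xi\ge1\}\cap\{\tau_{\xi'}\ge1\}=\emptyset\quad\textrm{for distinct lifts }\xi,\xi'\textrm{ of }x.
\end{equation}
Indeed, a point $t$ of the intersection would give $|\xi-\xi'|_v\le2e^{-1-\lambda_v(t)}$ for all $v$, contrary to~\eqref{eqn:product}.

The letter $\CF$ always denotes a finite nonempty subset of $\Z^k\setminus\{0\}$. For $z\in X^k$ set
$$D^\CF_z=\max_{\chi\in\CF}D_{\chi\cdot z}.$$
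This is the function $D_\Xi$ for a union $\Xi$ of at most $|\CF|$ cosets of $A$. The set
$$G_\CF(\eps,c)=\{z\in X^k:D^\CF_z(t)\le\eps|t|+c\textrm{ for all }t\in\R^3\}$$
is compact, since $D_x(t)$ is lower semicontinuous in $x$. We call $z$ \emph{$(\CF,\eps)$-Diophantine} if it lies in $G_\CF(\eps,c)$ for some $c$.

\subsection{Diophantine approximation}
We use two results from Diophantine approximation. The first is Schlickewei's $p$-adic form of Schmidt's Subspace Theorem.

\begin{theorem}[{\cite{Schlickewei}; see~\cite[Section 7.2]{BombieriGubler}}]\label{thm:subspace}
Let $m\ge1$ and $\delta>0$. For each $v\in S$ let $L_{v,1},\ldots,L_{v,m}$ be linearly independent linear forms in $m$ variables with rational coefficients. Then there are $c>0$ and finitely many proper subspaces of $\Q^m$ such that every $y\in A^m$ outside these subspaces satisfies
$$\prod_{v\in S}\prod_{j=1}^m|L_{v,j}(y)|_v\ge c|y|^{-\delta},\qquad\textrm{where }|y|=\max_{v\in S}\max_j|y_j|_v.$$
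\end{theorem}

The usual statement involves the height of $y$, which is at most $|y|^s$. The case $m=1$ follows from~\eqref{eqn:product}. The second result is the standard consequence of the lower bounds for linear forms in real and $p$-adic logarithms.

\begin{theorem}[Baker~\cite{Baker}, K.~Yu~\cite{KunruiYu}]\label{thm:baker}
There exists $C_0$ such that $|g_n-1|_v\ge(2+|n|)^{-C_0}$ for all $v\in S$ and all nonzero $n\in\Z^3$.
\end{theorem}

We record one consequence.

\begin{lemma}\label{lemma:slab}
There exists $C_2$ such that if $T\ge2$, $R\ge T^{C_2}$, and $I\subset\R$ is an interval of length $1/T$, then at most $CR^2/T$ points $n\in\Z^3\cap B(0,R)$ satisfy $\lambda_\infty(n)\in I$.
\end{lemma}
\begin{proof}
By Dirichlet's theorem there is $n'\in\Z^3$ with $|n'|\le CT$ and $0<\lambda_\infty(n')\le1/T$. Theorem~\ref{thm:baker} gives $\lambda_\infty(n')\ge T^{-C}$. Hence some multiple $n''$ of $n'$ satisfies $1/T<\lambda_\infty(n'')\le2/T$ and $T|n''|\le T^{C_2}$. The translates of the set in question by $in''$, for $0\le i\le T$, are disjoint. They lie in the part of $B(0,2R)$ where $\lambda_\infty$ belongs to a fixed interval of length $3$, and this region contains at most $CR^2$ lattice points.
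\end{proof}

\section{Proof of Theorem~\ref{thm:torus}}\label{sec:torus}
We prove the following version of Theorem~\ref{thm:torus} on the solenoid.

\begin{theorem}\label{thm:solenoid}
For every $k\ge1$ and $\delta>0$ there exist $\CF$ and $\eps,R_0>0$ such that the following holds. If $z\in X^k$ and $D_z^\CF\le\eps R$ on a ball $B\subset\R^3$ of radius $R\ge R_0$, then $\{\pi(g_nz):n\in B\cap\Z^3\}$ is $\delta$-dense in $\T^k$.
\end{theorem}

To deduce Theorem~\ref{thm:torus}, let $M=\max_{\chi\in\CF}|\chi|$ and suppose $y$ satisfies~\eqref{eqn:hypothesis} with $\eps/4$ in place of $\eps$. Choose $z\in X^k$ with $\pi(z)=y$. Then $D_z^\CF\le\eps N/4+\Lambda$ on $[0,N]^3$, so for large $N$ Theorem~\ref{thm:solenoid} applies to the ball inscribed in this cube.

\subsection{Counting lifts}
The next lemma is the only place where the Subspace Theorem enters the proofs of our two theorems. Note that it is uniform in $x$.

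\begin{lemma}\label{lemma:count}
For every $K\ge2$ there exists $L_0(K)$ such that if $L\ge L_0(K)$, $x\in X$, and $B$ is a ball of radius $KL$, then at most $CK\log K$ lifts $\xi$ of $x$ satisfy $\max_B\tau_\xi\ge L$.
\end{lemma}
\begin{proof}
Fix $K$ and $N\ge2$. Suppose that along a sequence of values $L\to\infty$ there are $x$, $B$, distinct lifts $\xi^1,\ldots,\xi^N$ of $x$, and points $t^i\in B$ with $\tau_{\xi^i}(t^i)\ge L$. We must show that $N\le CK\log K$. Replacing $x$ by some $g_nx$, we may assume $|t^i|\le2KL$. Set
$$w_{i,v}=\lambda_v(t^i),\qquad a_i=\xi^i-\xi^1\in A.$$
Then $\sum_vw_{i,v}=0$ and $|w_{i,v}|\le2\Lambda KL$. For each $v$, order $\{1,\ldots,N\}$ so that $w_{i,v}$ is nonincreasing, and call this the $v$-order. Since $|\xi^i_v|_v\le e^{-L-w_{i,v}}$, we have
\begin{equation}\label{eqn:differences}
|a_i-a_{i'}|_v\le2e^{-L-w_{i,v}}\quad\textrm{if }i'\textrm{ precedes }i\textrm{ in the }v\textrm{-order}.
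\end{equation}

Pass to a subsequence along which the orders do not change. Let $U\subset\Q^N$ be a subspace of least dimension which contains $(a_1,\ldots,a_N)$ for infinitely many terms of the sequence, and keep only those terms. Then each proper subspace of $U$ contains only finitely many terms. The coordinate functionals $\ell_1,\ldots,\ell_N\in U^*$ are distinct, because the $a_i$ are. For nonempty $J\subset\{1,\ldots,N\}$ let $\dim J$ be the dimension of the affine span of $\{\ell_i:i\in J\}$. By a basis of $J$ we mean a subset of $J$ which indexes an affine basis of this span.

Suppose $\dim J=m\ge1$, and for each $v$ let $i_0(v),\ldots,i_m(v)$ be a basis of $J$, listed in the $v$-order. We claim that for all large $L$ in our sequence,
\begin{equation}\label{eqn:weights}
\sum_{v\in S}\sum_{j=1}^mw_{i_j(v),v}\le-(ms-1)L.
\end{equation}
To see this, let $y\in A^m$ have coordinates $a_{i_j(\infty)}-a_{i_0(\infty)}$. It is the image of $(a_1,\ldots,a_N)$ under a fixed surjection $U\to\Q^m$, so it eventually leaves every proper subspace. Also $|y|\le2e^{2\Lambda KL}$ by~\eqref{eqn:differences}. For each $v$ the numbers $a_{i_j(v)}-a_{i_0(v)}$, $1\le j\le m$, are the values at $y$ of fixed linearly independent rational linear forms. Theorem~\ref{thm:subspace} with $\delta=1/(4\Lambda K)$, together with~\eqref{eqn:differences}, gives
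$$\exp\Bigl(-msL-\sum_{v\in S}\sum_{j=1}^mw_{i_j(v),v}\Bigr)\ge ce^{-L/2}$$
with $c>0$ independent of $L$. This proves~\eqref{eqn:weights}.

We apply~\eqref{eqn:weights} in two ways. First take the same basis for every $v$. The left side is then $-\sum_vw_{i_0(v),v}\ge-2s\Lambda KL$, and so
\begin{equation}\label{eqn:dimbound}
\dim J\le2\Lambda K+1.
\end{equation}

Next let $H_m=\sum_{j=1}^m1/j$, with $H_0=0$. We show by induction on $m$ that
\begin{equation}\label{eqn:sizebound}
|J|\le1+smH_m\quad\textrm{whenever }\dim J=m.
\end{equation}
For $m=0$ this holds because the $\ell_i$ are distinct. Suppose $m\ge1$ and $|J|>1+smH_m$. For each $v$, delete from $J$ its first element in the $v$-order, and let $J'$ be what remains. Then
$$|J'|>1+smH_m-s=1+smH_{m-1}.$$
Fix $v$, and choose a basis greedily: $i_0(v)$ is the first element of $J$ in the $v$-order, and $i_j(v)$ is the first element whose functional lies outside the affine span of those already chosen. For $1\le j\le m$, the elements of $J$ which precede $i_j(v)$ form a set of dimension $j-1$, and one of them, namely $i_0(v)$, is not in $J'$. By induction, the number of elements of $J'$ which precede $i_j(v)$ is at most
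$$s(j-1)H_{j-1}\le\frac{j-1}{m}|J'|.$$
Thus for every real $w$, the proportion of $i\in J'$ with $w_{i,v}>w$ is at most the proportion of $j\in\{1,\ldots,m\}$ with $w_{i_j(v),v}>w$. It follows that
$$\frac1m\sum_{j=1}^mw_{i_j(v),v}\ge\frac1{|J'|}\sum_{i\in J'}w_{i,v}.$$
The sum over $v$ of the right side is zero, which contradicts~\eqref{eqn:weights}. This proves~\eqref{eqn:sizebound}. Taking $J=\{1,\ldots,N\}$ in~\eqref{eqn:dimbound} and~\eqref{eqn:sizebound} gives $N\le CK\log K$.
\end{proof}

We also need to know that the polyhedra $\{\tau_\xi\ge0\}$ cannot be long and thin.

\begin{lemma}\label{lemma:shape}
There exists $C_1$ such that if $H>0$, $\tau_\xi(t_0)\ge0$, and $\tau_\xi\le H$ on $B(t_0,C_1H)$, then $\{\tau_\xi\ge0\}\subset B(t_0,C_1H)$.
\end{lemma}
\begin{proof}
We claim that each $S'\subset S$ satisfies one of the following:
\begin{enumerate}
\item[(i)] there is $w\in\R^3$ with $\lambda_v(w)\le-2$ for all $v\in S'$;
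\item[(ii)] $|t|\le C\max_{v\in S'}\lambda_v(t)$ for all $t\in\R^3$.
\end{enumerate}
If (i) fails, then $0$ is in the convex hull of $\{\lambda_v:v\in S'\}$, say $\sum_{v\in S'}c_v\lambda_v=0$ with the $c_v\ge0$ not all zero. Since $\lambda_v(1,1,1)<0$ for finite $v$, we have $\infty\in S'$ and $c_\infty>0$. Let $W$ be the common kernel of the $\lambda_v$ with $v$ finite and $c_v>0$. It is a rational subspace on which $\lambda_\infty$ vanishes, so $W=0$ by multiplicative independence. Any $t$ with $\max_{v\in S'}\lambda_v(t)\le0$ lies in $W$, and (ii) follows by compactness of the unit sphere.

Fix a vector $w$ for each $S'$ satisfying (i), and let $M$ exceed all the numbers $2+\Lambda|w|$. Now let $S'$ be the set of $v$ with $-\log|\xi_v|_v-\lambda_v(t_0)\le MH$. In case (i) we get $\tau_\xi(t_0+Hw)\ge2H$, which is excluded if $C_1\ge M$. In case (ii), $\tau_\xi(t)\ge0$ implies $\lambda_v(t-t_0)\le MH$ for all $v\in S'$, and hence $|t-t_0|\le CMH$.
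\end{proof}

\subsection{Diophantine points along a plane}

\begin{proposition}\label{prop:plane}
Given $m\ge1$ and $\eps,\eta>0$, there exist $\eps',c,R_0>0$ such that the following holds. Suppose $\Xi\subset\BA$ is contained in $m$ cosets of $A$, $R\ge R_0$, and $D_\Xi\le\eps'R$ on $B(t_0,R)$. Let $\Pi$ be a plane through $t_0$. Then there are at least $R^{2-\eta}$ points $n\in\Z^3\cap B(t_0,R/2)$ which are within distance $1$ of $\Pi$ and satisfy
\begin{equation}\label{eqn:goodsite}
D_\Xi(t)\le\eps|t-n|+c
\end{equation}
for all $t\in B(t_0,R)$. If $D_\Xi(t)\le\eps'\max\{R,|t-t_0|\}$ for all $t\in\R^3$, then~\eqref{eqn:goodsite} holds for all $t\in\R^3$.
\end{proposition}
\begin{proof}
We may assume $\eps\le1/(2C_1)$ and $\eta\le1$. Let $K$ be a large integer, depending on $m,\eps,\eta$, with $\theta=K^{-1/2}\le\eps/2$ and $K^{\eta/2}\ge2$. Set $\eps'=\theta/4$. Call a square $Q\subset\Pi$ of side $\rho$ \emph{clear} if
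$$D_\Xi(t)\le\max\{\theta\rho,\ \eps\dist(t,Q)\}\quad\textrm{for all }t\in B(t_0,R).$$
A square $Q_0$ of side $R/4$ centered at $t_0$ is clear. Let $Q\subset Q_0$ be a clear square of side $\rho\ge\rho_0$, where $\rho_0\ge2K$ is large in terms of $K$, and divide it into $K^2$ equal subsquares. We claim that at least half of them are clear.

Suppose the subsquare $Q'$ is not clear. Then there are $\xi\in\Xi$ and $t\in B(t_0,R)$ with
$$\tau_\xi(t)>\max\{\theta\rho/K,\ \eps\dist(t,Q')\}.$$
Since $Q$ is clear and contains $Q'$, this forces $\tau_\xi(t)\le\theta\rho$, and hence $\dist(t,Q)<\theta\rho/\eps$. Every point of $B(t,2C_1\theta\rho)$ is therefore within distance $2\theta\rho/\eps\le\rho$ of $Q$. So this ball lies in $B(t_0,R)$, and $\tau_\xi\le2\theta\rho$ on it. By Lemma~\ref{lemma:shape} the ball contains $\{\tau_\xi\ge0\}$. Thus $\tau_\xi$ has a global maximum $h_\xi\in(\theta\rho/K,2\theta\rho]$, attained at some point $t_\xi$ within distance $\rho$ of $Q$. We fix one such point for each $\xi$. Lemma~\ref{lemma:shape} with $H=h_\xi$ gives $|t-t_\xi|\le C_1h_\xi$, and so
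$$\dist(t_\xi,Q')\le2h_\xi/\eps.$$

Let $J$ be the power of two with $\rho/J<h_\xi\le2\rho/J$, so that $K^{1/2}/2\le J\le2K^{3/2}$. The points $t_\xi$ lie in a ball of radius $2\rho$. If $\rho_0$ is large enough, Lemma~\ref{lemma:count} shows that at most $CmJ\log J$ elements $\xi$ have a given value of $J$. Each of them accounts for at most $C(1+K/(\eps J))^2$ subsquares $Q'$. The number of subsquares which are not clear is therefore at most
$$Cm\eps^{-2}\log K\sum_J\Bigl(J+\frac{K^2}J\Bigr)\le Cm\eps^{-2}K^{3/2}\log K.$$
This is less than $K^2/2$ for large $K$, which proves the claim.

Starting from $Q_0$, subdivide until the side first drops below $\rho_0$. If this takes $d$ steps then $K^d>R/(4\rho_0)$, and for large $R$ we obtain at least $(K^2/2)^d\ge K^{d(2-\eta/2)}\ge R^{2-\eta}$ clear squares. Their side is at least $2$, so lattice points nearest to their centers are distinct. These points satisfy~\eqref{eqn:goodsite} on $B(t_0,R)$ with $c=\rho_0+1$. For the last assertion, note that $|t-t_0|\le2|t-n|$ when $t\notin B(t_0,R)$, and that $2\eps'\le\eps$.
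\end{proof}

When $D_\Xi\ge D_z^\CF$, the validity of~\eqref{eqn:goodsite} on all of $\R^3$ implies $g_nz\in G_\CF(\eps,c)$. It is important below that $c$ depends only on $m,\eps$ and $\eta$.

\subsection{Positive dimension}
Set $\kappa=1/(5C_0)$.

\begin{proposition}\label{prop:dimension}
Given $k$, $\CF$ and $\eps_2>0$, there exists $\eps_1>0$ such that the following holds. Suppose $Z\subset X^k$ is closed and $\Z^3$-invariant, and $Z\cap G_\CF(\eps_1,c)$ is infinite for some $c$. Then $Z\cap G_\CF(\eps_2,c')$ has upper box dimension greater than $\kappa$ for some $c'$.
\end{proposition}
\begin{proof}
Let $\eps'$ and $c'$ be given by Proposition~\ref{prop:plane} for $m=2|\CF|$, $\eps=\eps_2$ and $\eta=1/2$. We specify $\eps_1$ below. By compactness there are $z,z'\in Z\cap G_\CF(\eps_1,c)$ at distance $e^{-L}$, with $L$ finite and arbitrarily large. Some coordinate of $z-z'$ has a lift $\xi$ with $\tau_\xi(0)=L$. Consider the convex polyhedron
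$$P=\{\tau_\xi\ge\Lambda+2\},$$
which has at most $s$ facets.

For large $L$ we have $B(0,L/2\Lambda)\subset P$, and $P\subset\{\lambda_{v_0}\le L\}$ for some $v_0$. So all rays from the origin in a cone of fixed aperture leave $P$ at distance between $L/2\Lambda$ and $CL$. It follows that $\partial P\cap B(0,CL)$ has area at least $L^2/C$, and the same then holds for the intersection of some facet with this ball. The inradius of a planar convex set is at least its area divided by its perimeter. Hence this facet contains a disc of radius $R=L/C_3$ whose center $t_0$ satisfies $|t_0|\le C_3L$. There is $v\in S$ such that
$$\tau_\xi(t)=-\log|\xi_v|_v-\lambda_v(t)=\Lambda+2\quad\textrm{on this disc}.$$

Choose $\eps_1$ with $\eps_1(1+C_3^2)<\eps'$. For large $L$, both $D^\CF_z(t)$ and $D^\CF_{z'}(t)$ are then at most $\eps'\max\{R,|t-t_0|\}$ for all $t$. Proposition~\ref{prop:plane} gives at least $R^{3/2}\ge L$ lattice points $n\in B(t_0,R/2)$, each within distance $1$ of the disc, such that $g_nz$ and $g_nz'$ both belong to $E=Z\cap G_\CF(\eps_2,c')$. For these $n$,
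$$|g_n\xi|\le e^{-2},\qquad|g_n\xi_v|_v\ge e^{-2\Lambda-2}.$$
Let $n\ne n'$ be two of them. Then $(g_n-g_{n'})\xi$ has norm less than $1/2$, so it is the shortest element of its coset. By Theorem~\ref{thm:baker} its norm is at least $e^{-2\Lambda-2}(2+L)^{-C_0}$. This is therefore a lower bound for the distance between $g_nz-g_nz'$ and $g_{n'}z-g_{n'}z'$.

Thus for arbitrarily large $L$, the pairs $(g_nz,g_nz')$ form an $L^{-2C_0}$-separated subset of $E\times E$ with at least $L$ elements. The upper box dimension of $E\times E$ is at least $1/(2C_0)$, so that of $E$ is at least $1/(4C_0)$.
\end{proof}

\subsection{Passing to a quotient}
Let $f(y)=\sum_{\chi\in\Omega}\hat f(\chi)e(\chi\cdot y)$ be a real trigonometric polynomial on $\T^k$, where $\Omega\subset\Z^k$ is finite. We associate to it the closed invariant set
$$Z_f=\{z\in X^k:f(\pi(g_nz))\le0\textrm{ for all }n\in\Z^3\}.$$
Let $\mathcal V(f)$ be the finite collection of proper subspaces of $\R^k$ which are spanned by subsets of $\Omega$, including the zero subspace. For $V\in\mathcal V(f)$ we define the real trigonometric polynomial
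$$f_V(y)=\sum_{\chi\in\Omega\cap V}\hat f(\chi)e(\chi\cdot y).$$

\begin{proposition}\label{prop:quotient}
Given $k$, $\CF$ and $\eps>0$, there exists $\eps_2>0$ such that the following holds. If $Z_f\cap G_\CF(\eps_2,c)$ has upper box dimension greater than $\kappa$ for some $c$, then $Z_{f_V}$ contains an $(\CF,\eps)$-Diophantine point for some $V\in\mathcal V(f)$.
\end{proposition}
\begin{proof}
Choose $0<\beta<1$ with $b^{(k+3)\beta}<2^\kappa$, and set $\alpha=\beta/(3k)$ and $\gamma=1/(3C_2)$. Let $\eps'$ and $c'$ be given by Proposition~\ref{prop:plane} for $m=|\CF|$, $\eps$ and $\eta=\alpha\gamma/2$. Choose $\eps_2$ with $\eps_2(1+4\Lambda/\beta)<\eps'$.

For infinitely many $N$ there is $E\subset Z_f\cap G_\CF(\eps_2,c)$ with $|E|\ge2^{\kappa N}$ whose points are more than $2^{-N}$ apart. Limits below are taken along such $N$, and implied constants do not depend on $N$. Let $T=b^j$ be the largest power of $b$ not exceeding $N^\gamma$.

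We first find a scale at which $E$ branches. For $z\in E$ let $y(z)\in[0,1)^k$ represent $\pi(b^{-N}z)$. By~\eqref{eqn:recover}, the points $y(z)$ lie in distinct $b$-adic cubes of side $b^{-2N}$. We claim that for some integer $h\in[\beta N,2N]$, some $b$-adic cube of side $b^{-h}$ has at least $T^\beta$ subcubes of side $b^{-h-j}$ which contain a point $y(z)$. Otherwise, starting at level $\lceil\beta N\rceil$ and descending $j$ levels at a time, we would get
$$|E|\le b^{k(\beta N+1)}b^{\beta(2N+j)}<2^{\kappa N}$$
for large $N$. Choose one $z$ for each of these subcubes, and let $U\subset\R^k$ be the set of the corresponding points $u(z)=b^{h+j}y(z)$. Then $|U|\ge T^\beta$, the diameter of $U$ is at most $T$, and its points lie in distinct unit lattice cubes.

Next we refine $U$ so that each $\chi\in\Omega$ is either almost constant or well spread on it. Start with $V=0$. Suppose there are $\chi\in\Omega\setminus V$ and a unit interval which contains $\chi\cdot u$ for more than $T^{-\alpha}|U|$ points $u\in U$. Then some interval of length $T^{-\alpha}$ contains $\chi\cdot u$ for at least $\frac12T^{-2\alpha}|U|$ points. Replace $U$ by the set of these points, replace $V$ by $V+\R\chi$, and repeat. After $k$ such steps $U$ would have at least $2^{-k}T^{\beta/3}$ points and diameter $O(T^{-\alpha})$, which is impossible for large $N$. So the process stops with $V\in\mathcal V(f)$. Passing to a subsequence, we assume $V$ does not depend on $N$.

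Fix $z_0$ with $u(z_0)$ in the final set $U$, and for $\chi\in\Omega$ and $x\in\R$ let
$$\psi_\chi(x)=\frac1{|U|}\sum_{u\in U}e\bigl(x\,\chi\cdot(u-u(z_0))\bigr).$$
If $\chi\in V$, then $\psi_\chi\to1$ uniformly on bounded sets. If $\chi\notin V$, then for every bounded interval $I$,
\begin{equation}\label{eqn:meansquare}
\int_I|\psi_\chi(x)|^2\,dx=O(T^{-\alpha}).
\end{equation}
Indeed, majorize the indicator function of $I$ by an integrable function with compactly supported Fourier transform, and expand the square. Only pairs $u,u'$ with $\chi\cdot(u-u')=O(1)$ contribute, and they make up a proportion $O(T^{-\alpha})$ of all pairs.

Set $w=b^{h+j-N}z_0$ and $R=\beta N/(2\Lambda)$. Let $u(z)\in U$ and $|n|\le R$. The point $b^{-N}(z-z_0)$ has a lift with real part $y(z)-y(z_0)$ which is integral at the finite places. Since $|g_nb^{h+j}|_v\le e^{\Lambda R}2^{-\beta N}\le1$ for finite $v$, multiplying this lift by $g_nb^{h+j}$ preserves integrality. Therefore
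$$\pi(g_nb^{h+j-N}z)=\pi(g_nw)+g_n\bigl(u(z)-u(z_0)\bigr)\quad\textrm{in }\T^k.$$
As $z\in Z_f$, the value of $f$ at this point is at most zero. Averaging over $U$ gives
\begin{equation}\label{eqn:average}
\sum_{\chi\in\Omega}\hat f(\chi)\,e\bigl(\chi\cdot\pi(g_nw)\bigr)\,\psi_\chi(g_n)\le0\quad\textrm{for }|n|\le R.
\end{equation}

We now choose $n$. For large $N$ we have $\sqrt3\,|h+j-N|\le2N$, so
$$D^\CF_w(t)\le\eps_2(|t|+2N)+c\le\eps'\max\{R,|t|\}.$$
Apply Proposition~\ref{prop:plane} to the plane $\lambda_\infty=0$. We get a set $\CN\subset\Z^3\cap B(0,R/2)$ with $|\CN|\ge R^{2-\eta}$ such that $|\lambda_\infty(n)|\le\Lambda$ and $g_nw\in G_\CF(\eps,c')$ for all $n\in\CN$.

Fix $n'\in\Z^3$ and $\chi\in\Omega\setminus V$. On $[-\Lambda-1,\Lambda+1]$ the function $x\mapsto|\psi_\chi(g_{n'}e^x)|^2$ is $O(T)$-Lipschitz, and by~\eqref{eqn:meansquare} its integral is $O(T^{-\alpha})$. Cover $[-\Lambda,\Lambda]$ by consecutive intervals of length $T^{-2}$. Since $T^{2C_2}\le N^{2/3}\le R$ for large $N$, Lemma~\ref{lemma:slab} applies to each of them, and we obtain
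$$\frac1{|\CN|}\sum_{n\in\CN}|\psi_\chi(g_{n+n'})|^2=O\bigl(R^\eta(T^{-\alpha}+T^{-1})\bigr)=O(N^{-\alpha\gamma/2}).$$
By dominated convergence, the average over $n\in\CN$ of
$$\sum_{n'\in\Z^3}2^{-|n'|}\sum_{\chi\in\Omega\setminus V}|\psi_\chi(g_{n+n'})|^2$$
tends to zero. So we can choose $n=n(N)\in\CN$ such that $\psi_\chi(g_{n+n'})\to0$ for every $n'\in\Z^3$ and every $\chi\in\Omega\setminus V$. For $\chi\in\Omega\cap V$ we have $\psi_\chi(g_{n+n'})\to1$, since $g_n\le e^\Lambda$.

Let $w_*\in G_\CF(\eps,c')$ be a limit point of the $g_{n(N)}w$. Evaluating~\eqref{eqn:average} at $n(N)+n'$ and passing to the limit gives $f_V(\pi(g_{n'}w_*))\le0$ for every $n'$. Thus $w_*\in Z_{f_V}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:solenoid}}

\begin{proposition}\label{prop:induction}
If $f$ is a real trigonometric polynomial on $\T^k$ with positive integral, then there exist $\CF$ and $\eps>0$ such that $Z_f$ contains no $(\CF,\eps)$-Diophantine point.
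\end{proposition}
\begin{proof}
We use induction on $k$. Let $V\in\mathcal V(f)$. If $V=0$, which is the only possibility when $k=1$, then $f_V$ is a positive constant and $Z_{f_V}$ is empty. Otherwise let $\chi_1,\ldots,\chi_{k'}$ be a basis of $V\cap\Z^k$, where $k'<k$. Then $f_V(y)=f'(\chi_1\cdot y,\ldots,\chi_{k'}\cdot y)$ for a real trigonometric polynomial $f'$ on $\T^{k'}$ with positive integral, and $z\mapsto(\chi_i\cdot z)_i$ maps $Z_{f_V}$ into $Z_{f'}$. Apply the inductive hypothesis to $f'$ and pull back the resulting characters. Since $\mathcal V(f)$ is finite, we obtain $\CF$ and $\eps$ such that no $Z_{f_V}$ contains an $(\CF,\eps)$-Diophantine point.

By Propositions~\ref{prop:quotient} and~\ref{prop:dimension}, there exists $\eps_1>0$ such that $Z_f\cap G_\CF(\eps_1,c)$ is finite for every $c$. Let $\eps'$ and $c$ be given by Proposition~\ref{prop:plane} for $m=|\CF|$, $\eps_1$ and $\eta=1$. Let $M\ge1$ be a common multiple of the orders of the torsion points in the finite set $E=Z_f\cap G_\CF(\eps_1,c)$.

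Suppose $z\in Z_f$ is $(\CF,\eps'/2)$-Diophantine. Then Proposition~\ref{prop:plane} applies with $t_0=0$ and every large $R$, so $g_nz\in E$ for infinitely many $n$. Two of these points coincide, so $z$ is a torsion point. It has the same order as an element of $E$, and hence $Mz=0$. Consequently, once $(M,0,\ldots,0)$ is added to $\CF$, the set $Z_f$ contains no $(\CF,\eps'/2)$-Diophantine point.
\end{proof}

We can now prove Theorem~\ref{thm:solenoid}. There are finitely many nonempty open sets such that any set meeting all of them is $\delta$-dense. So it suffices to find $\CF,\eps,R_0$ which ensure that the set in the theorem meets one given nonempty open set $O\subset\T^k$. Choose a real trigonometric polynomial $f$ with positive integral such that $f\le0$ off $O$. Let $\CF$ and $\eps$ be given by Proposition~\ref{prop:induction}, and let $\eps'$ and $c$ be given by Proposition~\ref{prop:plane} for $m=|\CF|$, $\eps$ and $\eta=1$. We show that $\CF$ and $\eps'$ have the required property for some $R_0$.

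If not, then for arbitrarily large $R$ there are $z\in X^k$ and a ball $B$ of radius $R$ such that $D_z^\CF\le\eps'R$ on $B$ and $\pi(g_nz)\notin O$ for all $n\in B\cap\Z^3$. Proposition~\ref{prop:plane} gives a point $w$ in the orbit of $z$ such that $D_w^\CF(t)\le\eps|t|+c$ for $|t|\le R/2$ and $\pi(g_nw)\notin O$ for $|n|\le R/2$. Any limit point of these $w$ as $R\to\infty$ lies in $Z_f\cap G_\CF(\eps,c)$, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:glasner}}\label{sec:glasner}
In this section $p,q,r$ are pairwise coprime. We prove the following stronger statement.

\begin{theorem}\label{thm:tuples}
For every $k\ge1$ and $\delta>0$, every sufficiently large set $Y\subset\T$ contains points $y_1,\ldots,y_k$ such that $\Sigma\cdot(y_1,\ldots,y_k)$ is $\delta$-dense in $\T^k$.
\end{theorem}

Theorem~\ref{thm:glasner} follows by taking $k>1/\eps$ and $\delta=\eps/2$, and approximating the point $(1/k,2/k,\ldots,k/k)$.

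By coprimality, each $\lambda_v$ is a positive multiple of one of the four functionals
$$\mu_0=\lambda_\infty,\quad\mu_1(t)=-t_1\log p,\quad\mu_2(t)=-t_2\log q,\quad\mu_3(t)=-t_3\log r.$$
Their sum is zero, and any three of them are coordinates on $\R^3$. We first show that, along a facet of the polyhedron belonging to one lift, there is a ball on which all the other lifts have small depth.

\begin{lemma}\label{lemma:facet}
Given $m\ge1$ and $\eps>0$, there exist $K\ge2$ and $L_0$ such that the following holds. Let $L\ge L_0$, $t_0\in\R^3$ and $0\le j\le3$. Suppose $\xi^1,\ldots,\xi^m\in\BA$ satisfy $\tau_{\xi^i}\ge1$ on
$$W=B(t_0,KL)\cap\{\mu_j\le\mu_j(t_0)-L\},$$
and let $\Xi=\{\xi^i+a:1\le i\le m,\ 0\ne a\in A\}$. Then there exists $t_*\in B(t_0,KL/2)$ such that $\mu_j(t_*)=\mu_j(t_0)$ and $D_\Xi\le\eps L$ on $B(t_*,L)$.
\end{lemma}
\begin{proof}
We may assume $\eps<1$ and $\eps L\ge1$. Let $\Pi=\{\mu_j=\mu_j(t_0)\}$. Suppose $\xi\in\Xi$ satisfies $\tau_\xi\ge1$ at two points $t,t'$ of the $L$-neighborhood of $\Pi\cap B(t_0,KL/2)$. We claim that $|t-t'|<C_4L$, for a suitable $C_4$ and all large $K$. If not, by concavity we may move $t'$ towards $t$ until $|t-t'|=C_4L$. Define $t''$ by $\mu_i(t'')=\max\{\mu_i(t),\mu_i(t')\}$ for $i\ne j$. Since the $\mu_i$ sum to zero,
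$$\mu_j(t'')=\max\{\mu_j(t),\mu_j(t')\}-\frac12\sum_{i=0}^3|\mu_i(t-t')|.$$
Thus $\lambda_v(t'')\le\max\{\lambda_v(t),\lambda_v(t')\}$ for all $v$, and so $\tau_\xi(t'')\ge1$. If $C_4$ is large, the same formula gives $\mu_j(t'')\le\mu_j(t_0)-L$. Also $|t''-t|\le CC_4L$, so $t''\in W$ for large $K$. This contradicts~\eqref{eqn:disjoint} and proves the claim.

Choose at least $K^2/C$ points of $\Pi\cap B(t_0,KL/2)$ which are $(C_4+2)L$-separated, and consider the balls of radius $L$ around them. By the claim, each $\tau_\xi$ with $\xi\in\Xi$ reaches $\eps L$ on at most one of these balls. By Lemma~\ref{lemma:count}, for large $L$ at most $Cm(K/\eps)\log(K/\eps)$ of them reach $\eps L$ anywhere in $B(t_0,KL)$. If $K$ is large, one of the balls is left over.
\end{proof}

We identify $\T$ with $[0,1)$, and regard a real number $y$ as the point $(y,0,\ldots,0)+A$ of $X$. The next proposition finds a ball of nonnegative times on which many points of $Y$ stay apart.

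\begin{proposition}\label{prop:separate}
Given $N\ge2$ and $\eps,R_0>0$, every sufficiently large $Y\subset[0,1)$ has a subset $Y'$ of size $N$ with the following property. There is a ball $B\subset[0,\infty)^3$ of radius $R\ge R_0$ such that $D_{y-y'}\le\eps R$ on $B$ for all distinct $y,y'\in Y'$.
\end{proposition}
\begin{proof}
Suppose there are finite counterexamples $Y_l$ with $|Y_l|\to\infty$. Choose $R_l\to\infty$ so that distinct points of $Y_l$ are at distance at least $e^{-R_l/l}$ in $\T$. For distinct $y,y'\in Y_l$, the function
$$t\mapsto D_{y-y'}(R_lt)/R_l$$
depends only on the unordered pair, is $\Lambda$-Lipschitz, and takes a value in $[0,1/l]$ at the origin. By the Arzel\`a--Ascoli theorem, all these functions lie in a set which is compact for locally uniform convergence. Partition this set into finitely many pieces of small diameter, color the pairs accordingly, and apply Ramsey's theorem. After passing to a subsequence and to subsets, still with $|Y_l|\to\infty$, we may then assume that the functions converge locally uniformly to a single function $\phi\ge0$, uniformly over the pairs in $Y_l$. Let $\CC=(0,\infty)^3$.

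\emph{Case 1: $\phi$ has a zero in $\CC$.} It suffices to find a ball in $\CC$, of some radius $\rho$, on which $\phi\le\eps\rho/2$, since its dilation by $R_l$ then serves as $B$ for large $l$. This is immediate if $\phi$ vanishes on $\CC$, so suppose $\phi(t')>0$ for some $t'\in\CC$.

For each $l$ choose one difference $x_l=y-y'$ and a lift $\xi^l$ of $x_l$ with $\tau_{\xi^l}(R_lt')=D_{x_l}(R_lt')$. Along a subsequence, $\tau_{\xi^l}(R_lt)/R_l$ converges locally uniformly to a function
$$\tau(t)=\min_{v\in S}(c_v-\lambda_v(t)),\qquad c_v\in(-\infty,\infty],$$
with $\tau\le\phi$ and $\tau(t')>0$. The open polyhedron $P=\{\tau>0\}$ meets $\CC$ but does not contain it. Hence some $t_0\in\CC$ lies in the relative interior of a facet of $P$.

Let $K$ be given by Lemma~\ref{lemma:facet} for $m=1$ and $\eps/4$. Choose $\rho$ so small that $B(t_0,2K\rho)\subset\CC$ and that, within this ball, $P$ coincides with a half-space $\{\mu_j<\mu_j(t_0)\}$. For large $l$ the lemma applies to $\xi^l$, with center $R_lt_0$ and $L=2\rho R_l$. Passing to the limit, we find $t_*\in B(t_0,K\rho)$ with $\mu_j(t_*)=\mu_j(t_0)$ such that $\phi\le\max\{\tau,\eps\rho/2\}$ on $B(t_*,2\rho)$. The half of this ball which lies outside $P$ contains the required ball of radius $\rho$.

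\emph{Case 2: $\phi>0$ on $\CC$.} In this case the differences are very close to elements of $A$, and we look for $B$ near a face of $\CC$. Let $m=\binom N2$. Let $\eps'$ and $c$ be given by Proposition~\ref{prop:plane} for $m$, $\eps/4$ and $\eta=1$, and let $K$ be given by Lemma~\ref{lemma:facet} for $m$ and $\eps'$. Fix $R\ge\max\{R_0,4c/\eps,1\}$, and set $Q=[(K\log b)^{-1},3]^3\subset\CC$.

For large $l$ we have $D_{y-y'}>1$ on $R_lQ$ for all distinct $y,y'\in Y_l$. By~\eqref{eqn:disjoint} and connectedness, there is a unique lift
$$\xi(y,y')=(y-y',0,\ldots,0)-a(y,y'),\qquad a(y,y')\in A,$$
with $\tau_{\xi(y,y')}>1$ on $R_lQ$. By uniqueness, $a(y',y)=-a(y,y')$. Evaluating at $R_l(1,1,1)$ gives $|y-y'-a(y,y')|_\infty\le b^{-R_l}$. By the choice of $R_l$, it follows that for fixed $y'$ the numbers $a(y,y')$ are distinct modulo $\Z$.

Color the pair $\{y,y'\}$ by a prime $v\in S$ with $|a(y,y')|_v\ge b^{4R}$ if there is one, and by $0$ otherwise. For the pairs of color $0$, the class of $a(y,y')$ modulo $\Z$ lies in a finite set which does not depend on $l$. So each point belongs to boundedly many such pairs. By Ramsey's theorem, for large $l$ there is $Y'\subset Y_l$ of size $N$ all of whose pairs have the same prime color $v$. By symmetry we may assume that $v$ divides $p$. Let $\xi^1,\ldots,\xi^m$ be the lifts $\xi(y,y')$ for $y>y'$ in $Y'$. Then
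\begin{equation}\label{eqn:nearface}
\tau_{\xi^i}(t)\le-4R\log b+t_1\log p\le0\quad\textrm{when }0\le t_1\le4R.
\end{equation}

Apply Lemma~\ref{lemma:facet} with $j=1$, $t_0=R_l(0,2,2)$ and $L=R_l/K$. Its hypothesis holds because $W\subset R_lQ$. We obtain $t_*\in B(t_0,R_l/2)$ on the plane $\{t_1=0\}$ such that $D_\Xi\le\eps'L$ on $B(t_*,L)$, where $\Xi$ consists of the remaining lifts of the $m$ differences. Proposition~\ref{prop:plane}, applied to this plane, gives $n\in B(t_*,L/2)$ with $|n_1|\le1$ such that
$$D_\Xi(t)\le\eps|t-n|/4+c\quad\textrm{on }B(n,L/2).$$
Let $B$ be the ball of radius $R$ centered at $n+(R+1,0,0)$. For large $l$ it lies in $[0,\infty)^3$ and in $B(n,L/2)$, and its points satisfy $0\le t_1\le4R$ and $|t-n|\le3R$. Hence $D_\Xi\le\eps R$ on $B$. Together with~\eqref{eqn:nearface}, this shows that $Y'$ and $B$ have the required property, a contradiction.
\end{proof}

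It remains to pass from differences to general linear combinations.

\begin{proof}[Proof of Theorem~\ref{thm:tuples}]
Let $\CF$ be given by Theorem~\ref{thm:solenoid}, let $M=\max_{\chi\in\CF}|\chi|$, and fix $N>M^2(2M+1)^k$. Suppose there are counterexamples $Y_l$ with $|Y_l|\to\infty$. By Proposition~\ref{prop:separate} there are points $z_l\in X^N$ with coordinates in $Y_l$, and balls $B(t^l,R_l)\subset[0,\infty)^3$ with $R_l\to\infty$, such that the difference of any two coordinates of $z_l$ has depth $o(R_l)$ on $B(t^l,R_l)$.

Passing to a subsequence, we may assume that for every $\chi\in\Z^N$ the limit
$$\phi_\chi(t)=\lim_{l\to\infty}\min\{1,\ D_{\chi\cdot z_l}(t^l+R_lt)/R_l\}$$
exists uniformly on the unit ball. Each $\phi_\chi$ is continuous and nonnegative. By Baire's theorem, some $t_*$ in the open unit ball lies on the boundary of none of the open sets $\{\phi_\chi>0\}$. Let $\Theta=\{\chi:\phi_\chi(t_*)>0\}$. Then $\Theta=-\Theta$, and $\phi_\chi$ vanishes near $t_*$ for every $\chi\notin\Theta$.

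Let $e_1,\ldots,e_N$ be the standard basis of $\Z^N$. We claim that for every $\chi\in\Z^N$ and $d\ge1$, at most $d$ indices $i$ satisfy $de_i+\chi\in\Theta$. Suppose there are $d+1$. Let $n$ be a lattice point nearest to $t^l+R_lt_*$, and write $x=(x_1,\ldots,x_N)=g_nz_l$. There is $c>0$ such that for large $l$ and each of these indices, $dx_i+\chi\cdot x$ has a lift $\xi^i$ with $|\xi^i|\le e^{-cR_l}$. The $d+1$ points $x_i-\xi^i/d$ of $X$ have the same image under multiplication by $d$. The kernel of this map is $d^{-1}A/A$, which has at most $d$ elements, so two of the points coincide. Then $\|x_i-x_{i'}\|\le2de^{-cR_l}$ for some $i\ne i'$, contrary to the choice of $z_l$. This proves the claim.

We can therefore choose indices $i_1,\ldots,i_k$ one at a time so that no nontrivial combination of $e_{i_1},\ldots,e_{i_k}$ with integer coefficients bounded by $M$ lies in $\Theta$. Indeed, at each step the claim excludes at most $M^2(2M+1)^k$ indices. Let $z'_l\in X^k$ consist of the corresponding coordinates of $z_l$. There is $\rho>0$ such that $D^\CF_{z'_l}=o(R_l)$ on the ball $B(t^l+R_lt_*,\rho R_l)\subset[0,\infty)^3$. By Theorem~\ref{thm:solenoid}, $\Sigma\cdot\pi(z'_l)$ is $\delta$-dense for large $l$, a contradiction.
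\end{proof}

\section{Corollaries}\label{sec:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:irc}]
If a closed invariant subset of $\CK(\T)$ does not have $\T$ as an element, then for some $\eps>0$ none of its elements is $\eps$-dense. Theorem~\ref{thm:glasner} then bounds their cardinality. This proves (1), and (2) follows by applying (1) to the support of the IRC.

For (3), let $Y\subset X$ be infinite and let $\eps>0$. Choose $j$ with $2^{-j}<\eps$, and let $N$ be given by Theorem~\ref{thm:glasner} for $\eps b^{-j}$. By~\eqref{eqn:recover}, the set $\pi(b^{-i}Y)$ has at least $N$ points when $i$ is large. So $\pi(gb^{-i}Y)$ is $\eps b^{-j}$-dense in $\T$ for some $g\in\Sigma$. Given $x\in X$, choose $y\in Y$ with $\|\pi(gb^{-i}y-b^{-j}x)\|<\eps b^{-j}$. Then~\eqref{eqn:recover} gives $\|gb^{j-i}y-x\|<\eps$. Thus $gb^{j-i}Y$ is $\eps$-dense in $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
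Given $\delta>0$, let $M$ and $\eps$ be as in Theorem~\ref{thm:torus}.

For (1) we use Ridout's theorem~\cite{Ridout}: if $\alpha$ is a real algebraic irrational and $\eta>0$, then there is $c>0$ with $\|g\alpha\|\ge cg^{-\eta}$ for all $g\in\Sigma$. Apply this with $\eta=\eps/(2\log b)$ to the numbers $\chi\cdot(\alpha_1,\ldots,\alpha_k)$ with $0<|\chi|\le M$. We get~\eqref{eqn:hypothesis} for all large $N$, so the orbit is $\delta$-dense, and $\delta$ was arbitrary.

For (2), let $\CH$ be the union of the subgroups $\{y:\chi\cdot y=0\}$ over $0<|\chi|\le M$. Suppose $\nu$ is invariant and $\nu(\CH)<1$. For $g\in\Sigma$, the set $g^{-1}\CH$ contains $\CH$ and has the same measure. So the restriction of $\nu$ to the complement of $\CH$ is invariant, and we may assume $\nu(\CH)=0$. Let $\theta=\min\{1,\eps/(2\log b)\}$. If~\eqref{eqn:hypothesis} fails for some $n$ and $\chi$, then
$$\|g_{n'}\chi\cdot y\|<e^{-\eps N/2}$$
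for all lattice points $n'\in n+[0,\theta N]^3$, and hence for at least $(\theta N)^3$ points of $\{0,\ldots,2N\}^3$. For each $\chi$, the expected number of such points is
$$(2N+1)^3\,\nu\bigl(\{y:\|\chi\cdot y\|<e^{-\eps N/2}\}\bigr)=o(N^3).$$
So for large $N$ some point of the support of $\nu$ satisfies~\eqref{eqn:hypothesis}, and the support is $\delta$-dense.

For (3), let $\nu$ be ergodic, and let $H\subset\T^k$ be a closed subgroup of least dimension with $\nu(H)>0$. By ergodicity $\nu(H)=1$. Write $H=F\oplus H^\circ$ with $F$ finite and $H^\circ$ a subtorus, and let $F_0=\{a\in F:\nu(a+H^\circ)>0\}$. By invariance each of $p,q,r$ permutes $F_0$, so for some $d\ge1$ the multipliers $p^d,q^d,r^d$ fix $F_0$ pointwise. For $a\in F_0$, the measure $E\mapsto\nu(a+E)$ on $H^\circ$ is invariant under these three multipliers. By the choice of $H$, it gives measure zero to every proper closed subgroup of $H^\circ$. Part (2), applied to $p^d,q^d,r^d$ and every $\delta$, shows that its support is $H^\circ$. Hence the support of $\nu$ is $F_0+H^\circ$.
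\end{proof}

\begin{thebibliography}{99}

\bibitem{AlonPeres}
N.~Alon and Y.~Peres. Uniform dilations. \emph{Geom. Funct. Anal.} 2 (1992), 1--28.

\bibitem{Baker}
A.~Baker. \emph{Transcendental Number Theory}. Cambridge University Press, 1975.

\bibitem{BerendPeres}
D.~Berend and Y.~Peres. Asymptotically dense dilations of sets on the circle. \emph{J. London Math. Soc. (2)} 47 (1993), 1--17.

\bibitem{BombieriGubler}
E.~Bombieri and W.~Gubler. \emph{Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{BLMV}
J.~Bourgain, E.~Lindenstrauss, P.~Michel and A.~Venkatesh. Some effective results for $\times a\times b$. \emph{Ergodic Theory Dynam. Systems} 29 (2009), 1705--1722.

\bibitem{BCZ}
Y.~Bugeaud, P.~Corvaja and U.~Zannier. An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$. \emph{Math. Z.} 243 (2003), 79--84.

\bibitem{FaltingsWustholz}
G.~Faltings and G.~W\"ustholz. Diophantine approximations on projective spaces. \emph{Invent. Math.} 116 (1994), 109--138.

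\bibitem{FishSanadhya}
A.~Fish and S.~Sanadhya. Criterion for Glasner property and IC-rigidity for actions on homogeneous space. arXiv:2611.20816, 2026.

\bibitem{Furstenberg}
H.~Furstenberg. Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation. \emph{Math. Systems Theory} 1 (1967), 1--49.

\bibitem{Glasner}
S.~Glasner. Almost periodic sets and measures on the torus. \emph{Israel J. Math.} 32 (1979), 161--172.

\bibitem{Host}
B.~Host. Nombres normaux, entropie, translations. \emph{Israel J. Math.} 91 (1995), 419--428.

\bibitem{KSirc}
B.~Kra and S.~Schmieding. Invariant random compacts. arXiv:2605.03993, 2026.

\bibitem{KSicrigid}
B.~Kra and S.~Schmieding. IC-rigidity and generalizations of a theorem of Mahler. arXiv:2611.05607, 2026.

\bibitem{LindenstraussWang}
E.~Lindenstrauss and Z.~Wang. Topological self-joinings of Cartan actions by toral automorphisms. \emph{Duke Math. J.} 161 (2012), 1305--1350.

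\bibitem{Maucourant}
F.~Maucourant. A nonhomogeneous orbit closure of a diagonal subgroup. \emph{Ann. of Math. (2)} 171 (2010), 557--570.

\bibitem{MeiriPeres}
D.~Meiri and Y.~Peres. Bi-invariant sets and measures have integer Hausdorff dimension. \emph{Ergodic Theory Dynam. Systems} 19 (1999), 523--534.

\bibitem{Ridout}
D.~Ridout. Rational approximations to algebraic numbers. \emph{Mathematika} 4 (1957), 125--131.

\bibitem{Schlickewei}
H.~P. Schlickewei. The $p$-adic Thue--Siegel--Roth--Schmidt theorem. \emph{Arch. Math. (Basel)} 29 (1977), 267--270.

\bibitem{Schmieding}
S.~Schmieding. Invariant random compacts for $\times p,\times q$ on the circle. arXiv:2611.16008, 2026.

\bibitem{HanYu}
H.~Yu. Times two, three, five orbits on $\T^2$. arXiv:2009.00441, 2020.

\bibitem{KunruiYu}
K.~Yu. $p$-adic logarithmic forms and group varieties III. \emph{Forum Math.} 19 (2007), 187--280.

\end{thebibliography}
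\end{document}
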